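\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\of}{\omega_{\mathrm{SRF}}}
\newcommand{\ofy}{\omega_{\mathrm{SRF},y}}
\newcommand{\owp}{\omega_{\mathrm{WP}}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\db}{\overline{\partial}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title[Optimal collapsing rates]{Optimal collapsing rates for the K\"ahler-Ricci flow and Ricci-flat metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the normalized K\"ahler-Ricci flow on compact K\"ahler manifolds with semiample canonical bundle and intermediate Kodaira dimension. With no assumption on the singular fibers, we prove that away from them the flow converges to the canonical metric on the base at the rate $e^{-t}$ in every $C^k$ norm. This rate is optimal. We also prove that the global Gromov-Hausdorff convergence is exponentially fast. Both results hold for collapsing Ricci-flat K\"ahler metrics as well.
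\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
This paper determines how fast K\"ahler metrics collapse along a Calabi-Yau fibration.

Let $(X,\omega_0)$ be a compact K\"ahler manifold of dimension $N=n+m$, with $n,m>0$. Let $\pi:X\to B$ be a holomorphic map with connected fibers onto an $m$-dimensional normal subvariety $B$ of a compact K\"ahler manifold $(Z,\chi)$. Write $S'$ for the union of the singular set of $B$ and the critical values of $\pi$, and put
$$S=\pi^{-1}(S'),\qquad B^\circ=B\setminus S',\qquad X^\circ=X\setminus S.$$
We omit $\pi^*$ from the notation. In the two settings described below, the fibers $X_y$ over $B^\circ$ are Calabi-Yau manifolds, and $X$ carries K\"ahler metrics $\omega(t)$ which collapse as $t\to\infty$ to a canonical metric $\omega_B$ on $B^\circ$ \cite{ST,To}.

Tosatti-Weinkove-Yang \cite{TWY} proved that $\omega(t)\to\omega_B$ in $C^0_{\rm loc}(X^\circ)$. For the K\"ahler-Ricci flow on a submersion over a base with $c_1<0$, they showed that the convergence is exponentially fast. After their Theorem 1.2 they raised two problems for the general case: to prove smooth convergence, and to prove exponential convergence.

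The first problem was solved by Hein-Tosatti \cite{HT} for Ricci-flat metrics and by Hein-Lee-Tosatti \cite{HLT} for the flow. The Gromov-Hausdorff limit has also been identified, by Song-Tian-Zhang \cite{STZ} and Sz\'ekelyhidi \cite{Sz} for Ricci-flat metrics on projective manifolds, and by Lee-Tosatti-Zhang \cite{LTZ} for the flow.

These results do not give a rate. The asymptotic expansions of \cite{HT,HLT} are local on the base, and the term coming from the fiberwise average of the potential is only shown to be $o(1)$; see also \cite{Kong}. The size of that term depends on what happens at the singular fibers. Rates are available in special cases where the metric can be constructed by gluing, as in \cite{GW,Li2}, but to our knowledge the second problem has remained open. We solve it here, with the best possible rate.

We write $\ofy$ for the Ricci-flat K\"ahler metric on $X_y$ in the class of $\omega_0|_{X_y}$, and $(\hat B,d_B)$ for the metric completion of $(B^\circ,\omega_B)$.

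\subsection{The rate of collapsing along the K\"ahler-Ricci flow}
Suppose that $K_X$ is semiample and that $X$ has Kodaira dimension $m$. Let $\pi:X\to B$ be the Iitaka fibration, with $Z$ a projective space and $\chi$ the multiple of the Fubini-Study metric for which $[\pi^*\chi]=-c_1(X)$. Let $\omega=\omega(t)$ solve
\begin{equation}\label{krf}
\frac{\partial}{\partial t}\omega=-\Ric(\omega)-\omega,\qquad \omega(0)=\omega_0.
\end{equation}
Here $\omega_B$ is the metric of Song-Tian \cite{ST}. It satisfies $\Ric(\omega_B)=-\omega_B+\owp$, where $\owp\ge0$ is the Weil-Petersson form.

\begin{theorem}\label{main1}
Let $\omega(t)$ be the solution of \eqref{krf}.
\begin{enumerate}
\item[(i)] For every compact $K\subset X^\circ$ and every $k\ge0$ there is $C$ such that
$$\|\omega(t)-\omega_B\|_{C^k(K,\omega_0)}\le Ce^{-t}\quad\text{for all }t\ge0.$$
\item[(ii)] For every compact $K'\subset B^\circ$ and every $k\geq 0$ there is $C$ such that
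$$\sup_{y\in K'}\|e^t\omega(t)|_{X_y}-\ofy\|_{C^k(X_y,\omega_0)}\le Ce^{-t}\quad\text{for all }t\ge0.$$
\item[(iii)] There are $C$ and $\eta>0$, with $\eta$ depending only on $\dim X$, such that
$$d_{\rm GH}\big((X,\omega(t)),(\hat B,d_B)\big)\le Ce^{-\eta t}\quad\text{for all }t\ge0.$$
\end{enumerate}
\end{theorem}

The rate in (i) is optimal in every example, because $\omega_B$ vanishes along the fibers while $\omega(t)$ has size $e^{-t}$ along them. We do not determine the optimal $\eta$ in (iii). Parts (i) and (iii) are the new assertions. Fiberwise decay is already contained in the expansions of \cite{HT,HLT}, and we include (ii) because it follows quickly from (i).

\subsection{The rate of collapsing of Ricci-flat metrics}
Suppose instead that $\omega_0$ is Ricci-flat, and let $\omega(t)$ be the Ricci-flat K\"ahler metric in the class $[\chi]+e^{-t}[\omega_0]$. Now $\omega_B$ is the limit metric of \cite{To}, with $\Ric(\omega_B)=\owp$. Neither $X$ nor $B$ is assumed to be projective.

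\begin{theorem}\label{main2}
Assertions {\rm(i)}, {\rm(ii)} and {\rm(iii)} of Theorem \ref{main1} hold for the Ricci-flat metrics $\omega(t)$.
\end{theorem}

\subsection{Remarks on the proofs}
We replace the maximum principle arguments of \cite{TWY} by global integral estimates. Let $f=(e^t\omega|_{X_y})^n/\ofy^n$, and let $\mu$ be the limit of the normalized volume forms. The central estimate is
\begin{equation}\label{central}
\int_X(\sqrt f-1)^2d\mu\le Ce^{-t},
\end{equation}
which for the flow is proved in a time-averaged form. If the semi Ricci-flat form $\of$ were semipositive, its trace with respect to $\omega$ would control the left side. It is not semipositive in general \cite{CGP}. We show that its negative part is at most $\owp$ times the logarithm of the inverse distance to $S'$. This loses a factor of $t$, which we recover from the fact that $\owp$ has mass $O(1/t)$ within distance $e^{-t}$ of $S'$.

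Next we push $\omega^{n+1}$ forward to the base. The potential of the resulting metric satisfies the linearized equation on $B^\circ$, with an error which is \emph{quadratic} in $\sqrt f-1$. Thus \eqref{central} gives the rate $e^{-t}$ in $L^1$. We then use the local bounds of \cite{HT,HLT} to pass to $C^k$. For (iii), we use the heat equation to show that $X$ and $B$ have almost the same $1$-Lipschitz functions.

Several ingredients have predecessors. Bounding $\of$ from below by means of the Green's function of the fiber is an idea of Braun-Choi-Schumacher \cite{BCS}, building on \cite{Sch}. For polarized one-parameter degenerations, logarithmic bounds for the potentials and the diameters of the fibers are due to Li \cite{Li} and Li-Tosatti \cite{LT}; see also \cite{Cao}. We need these bounds over a base of any dimension, and prove them directly. Comparing spaces through their Lipschitz functions goes back to Gromov \cite{Gr}. Heat kernel methods are applied to Gromov-Hausdorff limits of noncollapsed flows in \cite{ZZ}.

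Section \ref{secprelim} fixes notation and recalls known results. Section \ref{secsing} contains the estimates near the singular fibers, and Section \ref{secint} the integral estimates. We prove parts (i) and (ii) of both theorems in Section \ref{secloc}, and part (iii) in Section \ref{secgh}.

\section{Preliminaries}\label{secprelim}

\subsection{Monge-Amp\`ere equations and known estimates}
We treat both settings together, putting $\kappa=1$ for the flow and $\kappa=0$ for Ricci-flat metrics. Throughout,
$$s=e^{-t},\qquad dd^c=i\partial\db,$$
and $C,c$ are positive constants independent of $t$. Unless we have restricted to a compact set, they are also independent of $y\in B^\circ$. The Laplacian of a K\"ahler metric is the trace of $dd^c$. We write $\Delta_B$ and $\Delta_y$ for the Laplacians of $\omega_B$ and $\ofy$.

Let $V=\int_{X_y}\omega_0^n$. The fiberwise Monge-Amp\`ere energy of $\phi\in C^\infty(X^\circ)$ is the function on $B^\circ$ given by
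$$E(\phi)(y)=\frac1{(n+1)V}\sum_{j=0}^n\int_{X_y}\phi\,(\omega_0+dd^c\phi)^j\wedge\omega_0^{n-j}.$$
Let $\of=\omega_0+dd^c\rho$ be the form on $X^\circ$ which restricts to $\ofy$ on each fiber, normalized by $E(\rho)=0$.

We recall the following from \cite[Sections 3.1 and 4.1]{TWY}. We have $\omega_B=\chi+dd^cv$, with $v$ bounded and smooth on $B^\circ$. The volume form $\Omega=\binom Nn\of^n\wedge\omega_B^m$ is uniformly equivalent to $\omega_0^N$, has total mass $\binom Nn\int_X\omega_0^n\wedge\chi^m$, and satisfies $dd^c\log\Omega=\kappa\omega_B$. Moreover
\begin{equation}\label{ma}
\omega=\hat\omega+dd^c\vp,\qquad \hat\omega=(1-\kappa s)\chi+s\omega_0,\qquad \omega^N=s^ne^u\Omega .
\end{equation}
For the flow, $\vp(0)=0$ and $u=\vp+\dot\vp-v$. For Ricci-flat metrics, $\int_X\vp\,\Omega=0$ and $u=O(s)$ is constant on $X$.

Let $\mu$, $\nu$ and $\mu_y$ be the probability measures proportional to $\Omega$, $\omega_B^m$ and $\ofy^n$. Then $\mu=\int\mu_y\,d\nu(y)$. Integrating \eqref{ma} gives
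\begin{equation}\label{mass}
\int_Xe^ud\mu=1+O(s).
\end{equation}

\begin{lemma}\label{known}
The following hold, where $K\subset X^\circ$ is any compact set.
\begin{enumerate}
\item[(a)] $|\vp|+|u|\le C$ and $\chi\le C\omega$ on $X$. For the flow, $\dot u=-R-m$ is uniformly bounded, where $R$ is the scalar curvature, and $u,\dot u\to0$ uniformly on $K$.
\item[(b)] $C_K^{-1}\hat\omega\le\omega\le C_K\hat\omega$ on $K$, and $\|\omega-(1-s)\omega_B-s\of\|_{C^0(K,\omega)}\to0$.
\item[(c)] $\|\omega\|_{C^k(K,\omega_0)}\le C_{K,k}$ for all $k$, and $\osc_{X_y}u\le C_Ks$ for $y\in\pi(K)$.
\item[(d)] There is $q=q(N)>1$ such that for all $g\in W^{1,2}(X)$,
$$\Big\|g-\int g\,d\mu\Big\|_{L^{2q}(\mu)}^2\le C\int_X|\nabla g|^2_{\omega}\,d\mu.$$
\end{enumerate}
\end{lemma}
\begin{proof}
For (a) and (b) see \cite{ST,ST3,To,FZ} and \cite[Sections 3 and 4]{TWY}; the convergence $R\to-m$ is due to Jian \cite{J}. The $C^k$ bounds in (c) are the main results of \cite{HT,HLT}. The bound on $\osc_{X_y}u$ is trivial if $\kappa=0$. For the flow it is proved in \cite{HLT} (see Section 1.4 there), even with $o(s)$ in place of $C_Ks$. Part (d) is \cite[Theorem 2.1]{GPSS}, which applies because $[\omega]$ is bounded and $\omega^N/\int_X\omega^N$ is uniformly equivalent to $\omega_0^N$.
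\end{proof}

As in \cite[Lemma 2.1]{DP}, fix a function $\sigma=\sum_{j,k}\vartheta_j^2|f_{jk}|^2\le1$ on $Z$ with $dd^c\log\sigma\ge-C\chi$. Here the $f_{jk}$ are local generators of the ideal of $S'$ and the $\vartheta_j$ are cutoff functions. If $S'=\emptyset$, take $\sigma=1$. Put
$$L=1-\log\sigma\ge1.$$
Then $e^{cL}\in L^1(\mu)$ for some $c>0$.

The $m\times m$ minors of $d\pi$ have no common zero outside $S$. By the Nullstellensatz, the largest of them has size at least $e^{-CL}$. Hence $e^{-CL}\Omega\le\omega_0^n\wedge\chi^m\le C\Omega$. Integrating over the fibers gives the first estimate below, and the second then follows:
\begin{equation}\label{rough}
c\chi^m\le\omega_B^m\le e^{CL}\chi^m,\qquad \ofy^n\le e^{CL}\omega_0^n|_{X_y}.
\end{equation}

\subsection{Horizontal parts}
Let $\theta$ be a real $(1,1)$-form on $X^\circ$ which is positive on the fibers. Its \emph{horizontal part} $\theta_H$ is its restriction to the $\theta$-orthogonal complement of the fibers, viewed as a Hermitian form on $\pi^*TB^\circ$. Its value on a vector is the minimum of $\theta$ over all lifts of that vector. Thus $\theta\ge0$ if and only if $\theta_H\ge0$, and $(\theta+\gamma)_H=\theta_H+\gamma$ if $\gamma$ comes from the base. We also have $\pi_*\theta^{n+1}=(n+1)\int_{X_y}\theta_H\,\theta^n$. For $\theta=\omega_0+dd^c\phi$ this gives
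\begin{equation}\label{push}
\frac1V\int_{X_y}\theta_H\,\theta^n=\beta+dd^cE(\phi),\qquad \beta:=\frac{\pi_*\omega_0^{n+1}}{(n+1)V}\ge0.
\end{equation}
Since $v$ is bounded, $\int_{X^\circ}\omega_0^{n+1}\wedge\omega_B^{m-1}$ is finite, so $\tr_{\omega_B}\beta\in L^1(\nu)$.

The function $f=(s^{-1}\omega|_{X_y})^n/\ofy^n$ satisfies
\begin{equation}\label{feq}
\int_{X_y}f\,d\mu_y=1,\qquad f\,\omega_H^m=e^u\omega_B^m,\qquad f\le e^{CL}.
\end{equation}
The second identity is \eqref{ma}. The inequality follows from it, using $\omega_H\ge c\chi$ and \eqref{rough}. We define
$$Q=u^2+(\sqrt f-1)^2,\qquad \E(t)=s+\int_XQ\,d\mu .$$
Note that $\E\le C$.

\subsection{Two elementary lemmas}

\begin{lemma}\label{taylor}
Let $u$ range over a bounded interval and $f$ over $(0,\infty)$.
\begin{enumerate}
\item[(a)] If $\Phi(u,f)$ is smooth and $|\Phi|\le C(1+f)$, then $\Phi$ differs from its first order Taylor polynomial at $(0,1)$ by $O(Q)$.
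\item[(b)] $n(f^{-1/n}-1)e^u+f-1\ge c(\sqrt f-1)^2-Cu^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Near $(0,1)$, part (a) is Taylor's theorem. Elsewhere $Q\ge c(1+f)$. In (b), the left side is at least $c(1+f)$ when $f$ is very large or very small. For $f$ in a compact interval, strict convexity gives $n(f^{-1/n}-1)+f-1\ge c(f-1)^2$, and the remaining term is $O(|u||f-1|)$.
\end{proof}

Applying (a) to $e^u$ and using \eqref{mass}, we get $\int u\,d\mu=O(\E)$. Since also $\int(f-1)d\mu=0$, every $\Phi$ as in (a) satisfies
\begin{equation}\label{Phi}
\int_X\Phi(u,f)\,d\mu=\Phi(0,1)+O(\E).
\end{equation}

\begin{lemma}\label{matrix}
If $\lambda_1,\dots,\lambda_m>0$ have geometric mean $g$, then
$$\max_i(\sqrt{\lambda_i}-1)^2\le2\Big(\sum_i\lambda_i-mg\Big)+2(\sqrt g-1)^2.$$
\end{lemma}
\begin{proof}
We may assume $m\ge2$. Replace both $\lambda_{\max}$ and $\lambda_{\min}$ by their geometric mean and apply the arithmetic-geometric means inequality. This gives $(\sqrt{\lambda_{\max}}-\sqrt{\lambda_{\min}})^2\le\sum\lambda_i-mg$. Now use $\lambda_{\min}\le g\le\lambda_{\max}$.
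\end{proof}

\section{Estimates near the singular fibers}\label{secsing}

\subsection{Potentials and diameters of the fibers}
Fix $y\in B^\circ$, write $L=L(y)$, and let $r=e^{-AL}$ for a large uniform constant $A$. Given $x\in X_y$, take coordinates $z$ centered at $x$ with $T_xX_y=\mathbb C^n\times\{0\}$. We obtain them from a fixed finite atlas by a translation and a unitary map.

By the lower bound for the minors of $d\pi$ and the implicit function theorem, $X_y$ contains a graph $D_x\ni x$ of slope at most $1$ over the ball of radius $4r$ in $\mathbb C^n$. Rescaling by $r^{-1}$, we identify $D_x$ with the Euclidean ball $\mathbb B_4$. Integrals over $\mathbb B_4$ refer to its Euclidean metric $\omega_E$.

Let $G=a\vartheta(z)\log(|z|^2+r^2)$, where $\vartheta$ is a fixed cutoff function equal to $1$ near $0$ and $a>0$ is small and fixed. Then $\omega_G=\omega_0+dd^cG$ satisfies
\begin{equation}\label{G}
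|G|\le CL,\qquad\omega_G\ge0\text{ on }X,\qquad\omega_G\ge c\,\omega_E\text{ on }D_x.
\end{equation}

\begin{lemma}\label{skoda}
There is $\alpha>0$, independent of $y$, such that every $\omega_0$-plurisubharmonic function $\phi$ on $X_y$ with $\sup\phi=0$ satisfies
$$\int_{X_y}e^{-\alpha\phi}\omega_0^n\le e^{CL}.$$
\end{lemma}
\begin{proof}
By regularization we may assume that $\phi$ is smooth. Let $M(x)$ be a median of $\phi$ on $D_x=\mathbb B_4$.

\emph{Step 1.} For $b_1<b_2$, let $\phi'=\min(\max(\phi,b_1),b_2)-b_1$. Then
$$\int_{X_y}i\partial\phi'\wedge\db\phi'\wedge\omega_G^{n-1}=-\int_{X_y}\phi'\,dd^c\phi\wedge\omega_G^{n-1}\le(b_2-b_1)V,$$
so $\int_{\mathbb B_4}|\nabla\phi'|^2\le C(b_2-b_1)$. Apply the Euclidean Sobolev-Poincar\'e inequality, with an exponent $2q_0>2$, to the truncations between $M(x)$ and $M(x)\pm\tau$. It shows that $\{|\phi-M(x)|\ge\tau\}$ has measure at most $C\tau^{-q_0}$ in $\mathbb B_4$. Hence
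\begin{equation}\label{bmo}
\int_{\mathbb B_4}|\phi-M(x)|\le C.
\end{equation}
The form $\omega_0$ has a uniformly bounded potential on $D_x$. The submean inequality and Skoda's uniform integrability theorem on the ball therefore give
\begin{equation}\label{locskoda}
\phi(x)\le M(x)+C,\qquad\int_{\mathbb B_1}e^{-\alpha(\phi-M(x))}\le C.
\end{equation}

\emph{Step 2.} If $\phi''$ is bounded and $\omega_0$-plurisubharmonic, then integration by parts gives
$$\Big|\int_{X_y}\phi''(\omega_G^n-\omega_0^n)\Big|\le2nV\sup|G|\le CL.$$
This applies to $(\phi-b)_+$ for every $b\in\mathbb R$. With $M=M(x)$, consider the function
$$g=(\Lambda-|\phi-M|)_+=(\phi-M+\Lambda)_+-2(\phi-M)_++(\phi-M-\Lambda)_+.$$
By \eqref{G} and \eqref{bmo},
$$\int_{X_y}g\,\omega_0^n\ge\int_{X_y}g\,\omega_G^n-CL\ge c\Lambda-CL.$$
Take $\Lambda$ to be a large uniform multiple of $L$. Then for every $x$, the set $\{|\phi-M(x)|<\Lambda\}$ has $\omega_0$-volume at least $c/2$. So a $2\Lambda$-separated set of values of $M$ has at most $2V/c$ elements.

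\emph{Step 3.} If $x,x'$ are within distance $cr$ in $(X_y,\omega_0)$, then $D_x\cap D_{x'}$ occupies a definite proportion of each chart. Then \eqref{bmo} gives $|M(x)-M(x')|\le C$. As $X_y$ is connected, any two values of $M$ are joined by a chain of values with steps at most $C$. Together with Step 2, this gives $\osc M\le CL$. At a maximum point of $\phi$ we have $M\ge-C$, so $M\ge-CL$ everywhere.

Finally, $X_y$ has volume $V$, so it is covered by at most $Cr^{-2n}$ of the sets $\mathbb B_1\subset D_x$. Summing \eqref{locskoda} over them proves the lemma.
\end{proof}

\begin{proposition}\label{fibers}
For all $y\in B^\circ$ and $t\ge0$,
$$\sup_{X_y}|\rho|\le CL,\qquad\osc_{X_y}\vp\le CsL,\qquad\operatorname{diam}(X_y,\ofy)^2\le CL.$$
\end{proposition}
\begin{proof}
We use Ko\l odziej's estimate in the following form \cite[Theorem A]{DGG}. Let $\theta$ and $\theta+dd^c\phi$ be K\"ahler metrics on a compact $n$-fold, and let $\mathfrak m$ be the normalized volume form of the second. If $\int e^{-(\phi'-\sup\phi')}d\mathfrak m\le A_0$ for all $\theta$-plurisubharmonic $\phi'$, then $\osc\phi\le C(n,A_0)$.

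By \eqref{rough} and \eqref{feq}, the normalized volume forms $\mathfrak m$ of $\omega_0+dd^c\rho$ and $\omega_0+dd^c(\vp/s)$ on $X_y$ are at most $e^{CL}\omega_0^n$. By Jensen's inequality, every $\phi$ as in Lemma \ref{skoda} satisfies
$$\int e^{-\alpha\phi/L}d\mathfrak m\le\Big(\int e^{-\alpha\phi}d\mathfrak m\Big)^{1/L}\le C.$$
Taking $\theta=(\alpha/L)\omega_0$, we find that $\rho$ and $\vp/s$ have oscillation at most $CL$ on $X_y$. Since $E(\rho)=0$, the function $\rho$ vanishes somewhere on $X_y$. The first two estimates follow.

For the diameter we adapt the argument of \cite{LT}. Let $d_y$ be the distance of $\ofy$, and fix one chart $D_x$. By \eqref{G},
$$\int_{\mathbb B_4}\tr_{\omega_E}\ofy\le C\int_{X_y}\ofy\wedge\omega_G^{n-1}\le C.$$
Averaging the lengths of straight segments, we find $x_0\in\mathbb B_1$ with $\int_{\mathbb B_1}d_y(x_0,\cdot)\le C$. Put
$$g=(\Lambda-d_y(x_0,\cdot))_+,\qquad \phi=G-\rho,\qquad\Theta=\sum_{j=0}^{n-1}\omega_G^j\wedge\ofy^{n-1-j}.$$
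Since $i\partial g\wedge\db g\le C\ofy$, integration by parts and the Cauchy-Schwarz inequality give
\begin{align*}
\Big|\int g\,(\omega_G^n-\ofy^n)\Big|^2&\le\int i\partial g\wedge\db g\wedge\Theta\int i\partial\phi\wedge\db\phi\wedge\Theta\\
&\le C\int\phi\,(\ofy^n-\omega_G^n)\le CL.
\end{align*}
Thus $\int g\,d\mu_y\ge c\Lambda-C\sqrt L$. If $\Lambda$ is a large uniform multiple of $\sqrt L$, the ball of radius $\Lambda$ about $x_0$ therefore has $\mu_y$-measure at least $c/2$.

Suppose that $d_y(x_0,x_1)=\varrho>2\Lambda$. This ball lies in the annulus about $x_1$ with radii $\varrho\pm\Lambda$. By Bishop-Gromov comparison, the annulus has measure at most $1-(\frac{\varrho-\Lambda}{\varrho+\Lambda})^{2n}\le4n\Lambda/\varrho$. Hence $\varrho\le C\Lambda$.
\end{proof}

We can now estimate the horizontal part of $\of$. Put
$$\Gamma=(\of)_H-\beta,\qquad W=\tr_{\omega_B}\owp,\qquad p=1+\tfrac1n.$$

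\begin{lemma}\label{srf}
We have $\int_{X_y}\Gamma\,d\mu_y=0$, and
$$\Gamma\ge-CL\,\owp,\qquad\|\tr_{\omega_B}\Gamma\|_{L^p(\mu_y)}\le CLW.$$
\end{lemma}
\begin{proof}
The first assertion is \eqref{push} with $\phi=\rho$. Let $Y\in T^{1,0}_yB^\circ$, and let $\tilde Y$ be its $\of$-horizontal lift along $X_y$. The metric induced by $\of$ on the relative canonical bundle has curvature $dd^c\log\Omega+\Ric(\omega_B)=\owp$. Schumacher's identity \cite{Sch,BCS} therefore reads
$$-\Delta_y\Gamma(Y,\bar Y)=|\db\tilde Y|^2_{\ofy}-\owp(Y,\bar Y).$$
In particular $\int|\db\tilde Y|^2d\mu_y=\owp(Y,\bar Y)$, and
$$\Gamma(Y,\bar Y)(x)=\int_{X_y}\mathcal G(x,\cdot)\,|\db\tilde Y|^2d\mu_y,$$
where $\mathcal G$ is the Green's function of $-\Delta_y$ with respect to $\mu_y$, with mean zero.

Let $D$ be the diameter of the Ricci-flat metric $\ofy$. By \cite{LY} and volume comparison, its heat kernel with respect to $\mu_y$ satisfies $0\le\mathcal H_\tau\le C(D^2/\tau)^n$ for $\tau\le D^2$. Its first eigenvalue is at least $cD^{-2}$, so $|\mathcal H_\tau-1|\le Ce^{-c\tau/D^2}$ for $\tau\ge D^2$. Now $\mathcal G=\int_0^\infty(\mathcal H_\tau-1)d\tau$ and $n(1-1/p)<1$. Hence $\mathcal G\ge-CD^2$ and $\|\mathcal G(\cdot,x)\|_{L^p(\mu_y)}\le CD^2$. Since $D^2\le CL$, the lemma follows.
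\end{proof}

\subsection{The mass of the Weil-Petersson form}
Fix a smooth nonincreasing function $\xi$ which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. The functions $\xi_k=\xi(L/k)$ have compact support in $B^\circ$ and increase to $1$.

\begin{lemma}\label{wp}
The following hold.
\begin{enumerate}
\item[(a)] $W\le e^{CL}$, and $\int_{\{L\ge T\}}W\,d\nu\le C/T$ for all $T>0$.
\item[(b)] $\int(|\nabla\xi_k|^2_{\omega_B}+|\Delta_B\xi_k|)\,d\nu\to0$ as $k\to\infty$.
\item[(c)] $\int_{B^\circ}\owp\wedge\chi^{m-1}=\int_{B^\circ}\owp\wedge\omega_B^{m-1}$.
\item[(d)] $\int_{X^\circ}\owp\wedge\omega_0^{N-1}<\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a resolution of $B$ which is an isomorphism over $B^\circ$ and on which the ideal of $S'$ defines a divisor with simple normal crossing support. Cover it by finitely many unit polydiscs in which this support is $\{z_1\cdots z_l=0\}$, such that the half-size polydiscs still cover. On a half-size polydisc put $\ell_j=-\log|z_j|^2$ and
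$$\omega_P=\sum_{j\le l}\frac{i\,dz_j\wedge d\bar z_j}{|z_j|^2\ell_j^2}+\sum_{j>l}i\,dz_j\wedge d\bar z_j.$$
Up to a smooth function, $L$ is a positive linear combination of $\ell_1,\dots,\ell_l$. Hence $i\partial\xi_k\wedge\db\xi_k$ and $\pm dd^c\xi_k$ are at most $C\omega_P$, and they vanish on $\{L<k\}$.

We also have the standard bound $\owp\le C\omega_P$ (cf.\ \cite[Appendix]{FL}). Indeed, over any holomorphic disc in $B^\circ$, a cyclic \'etale cover of bounded degree makes the canonical bundles of the fibers trivial. Then $\owp$ is the curvature of the top Hodge bundle of a polarized real variation of Hodge structure, and is bounded by the Hodge metric. By the Schwarz lemma for period maps \cite{GS}, it is at most a uniform multiple of the Poincar\'e metric of the disc. We apply this to the universal covers of the coordinate curves.

Let $I\subset\{1,\dots,m\}$, and let $\Sigma$ be a slice of the half-size polydisc on which the $z_j$, $j\in I$, are nonzero constants. Since $\omega_B$ has bounded local potentials, the Chern-Levine-Nirenberg inequality \cite[Chapter III.3]{De} gives
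$$\int_{\Sigma\cap B^\circ}\Big(1+\sum_{j\notin I}\ell_j\Big)\omega_B^{m-|I|}\le C,$$
uniformly in the slice. Each summand of $\omega_P$ is a finite measure in one variable $z_j$, and gives mass $O(1/T)$ to $\{\ell_j\ge cT\}$. Moreover, $L\ge T$ implies $\ell_j\ge cT$ or $\sum_{j'\ne j}\ell_{j'}\ge cT$. Fubini's theorem, with $|I|=1$ and then $|I|=2$, gives
\begin{equation}\label{poinc}
\int_{\{L\ge T\}}\omega_P\wedge\omega_B^{m-1}\le\frac CT,\qquad\int\omega_P^2\wedge\omega_B^{m-2}<\infty\quad(\text{if }m\ge2).
\end{equation}
The first estimate proves (b) and the integral bound in (a). Letting $t\to\infty$ in Lemma \ref{known}(a) gives $\chi\le C\omega_B$. The Nullstellensatz gives $\omega_P\le e^{CL}\chi$. Hence $W\le e^{CL}$.

For (c) we may assume $m\ge2$. Then
$$\int\xi_k\,\owp\wedge(\omega_B^{m-1}-\chi^{m-1})=\sum_{j=0}^{m-2}\int v\,dd^c\xi_k\wedge\owp\wedge\omega_B^j\wedge\chi^{m-2-j},$$
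and the right side tends to $0$ by the second estimate in \eqref{poinc}.

For (d), the Gauss equation gives $\Ric(\chi|_{B^\circ})\le C\chi$. So
$$0\le\owp\le C\chi+dd^c\big(\kappa v-\log(\omega_B^m/\chi^m)\big).$$
The function in parentheses is bounded above, by \eqref{rough}. It therefore extends to a quasi-plurisubharmonic function on $X$, and (d) follows.
\end{proof}

\subsection{The heat semigroup of the base}
By Lemma \ref{known}(b), $\omega_H\to\omega_B$ locally uniformly. Letting $t\to\infty$ in Lemma \ref{known}(d), we obtain
\begin{equation}\label{sobB}
\|g-\bar g\|^2_{L^{2q}(\nu)}\le C\int|\nabla g|^2_{\omega_B}d\nu,\qquad\bar g:=\int g\,d\nu,
\end{equation}
for $g\in C_c^\infty(B^\circ)$. By Lemma \ref{wp}(b), bounded Lipschitz functions lie in the $W^{1,2}$ closure of $C_c^\infty(B^\circ)$, so \eqref{sobB} holds for them too.

Let $P_\tau$ be the semigroup generated by the Friedrichs extension of $\Delta_B$. It is a contraction on every Lebesgue space, and by the last remark it preserves constants. Put $q'=q/(q-1)$. By \eqref{sobB}, it has a spectral gap $\lambda>0$, and $\|P_\tau\|_{L^1\to L^\infty}\le C\tau^{-q'}$ for $\tau\le1$ \cite[Section 2.4]{Da}. Fix $p_0\in(1,2]$ with $q'(1-1/p_0)\le\frac12$. For $g\in L^1(\nu)$ with $\bar g=0$, it follows that
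\begin{equation}\label{semi}
\|P_\tau g\|_{1}\le Ce^{-\lambda\tau}\|g\|_1,\qquad\|P_\tau g\|_{p_0}\le C(1+\tau^{-1/2})e^{-\lambda\tau}\|g\|_1.
\end{equation}

\begin{lemma}\label{parts}
Let $g$ be bounded and smooth on $B^\circ$, with $\Delta_Bg\ge-g_0$ for some $g_0\in L^1(\nu)$. Then $\Delta_Bg$ is integrable, with integral zero. Moreover $\Delta_B(\xi_kg)\to\Delta_Bg$ in $L^1(\nu)$, with norms bounded in terms of $\|g\|_\infty$ and $\|g_0\|_1$.
\end{lemma}
\begin{proof}
We have $\int\xi_k\Delta_Bg\,d\nu=\int g\Delta_B\xi_k\,d\nu\to0$, so the first claim follows by monotone convergence. Integrating $\Delta_B(g^2)$ against $\xi_k$ then bounds $\nabla g$ in $L^2$. Now expand $\Delta_B(\xi_kg)$ and use Lemma \ref{wp}(b).
\end{proof}

\section{Integral collapsing estimates}\label{secint}

\subsection{The volume forms of the fibers}
We begin with the information provided by cohomology.

\begin{lemma}\label{traces}
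For $\gamma=\omega_B$ and for $\gamma=\owp$,
\begin{equation}\label{tr1}
\int_X(\tr_\omega\gamma)\,e^ud\mu=\int\tr_{\omega_B}\gamma\,d\nu+O(s).
\end{equation}
If $C_1$ is fixed and $\theta$ is any smooth form on $X$ in the class $[\omega_0+C_1\chi]$, then
\begin{equation}\label{tr2}
s\int_X(\tr_\omega\theta)\,e^ud\mu=n+O(s).
\end{equation}
Finally, the eigenvalues $\lambda_i$ of $\omega_B$ with respect to $\omega_H$ satisfy
\begin{equation}\label{eig}
\int_X\max_i(\sqrt{\lambda_i}-1)^2d\mu\le C\E.
\end{equation}
\end{lemma}
\begin{proof}
In both cases $\gamma$ has finite mass on $X^\circ$. Its extension by zero is closed, by the Skoda-El Mir theorem \cite[Chapter III.2]{De}. So the left side of \eqref{tr1} equals
$$\frac{N\int_{X^\circ}\gamma\wedge\hat\omega^{N-1}}{s^n\int_X\Omega}=\frac{m\int_{B^\circ}\gamma\wedge\chi^{m-1}}{\int_{B^\circ}\chi^m}+O(s),$$
where we used $\gamma\wedge\chi^m=0$. On the right we may replace $\chi$ by $\omega_B$, by Lemma \ref{wp}(c) and the boundedness of $v$. This proves \eqref{tr1}. Expanding $\int_X(\omega_0+C_1\chi)\wedge\hat\omega^{N-1}$ in the same way gives \eqref{tr2}.

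The $\lambda_i$ have sum $\tr_\omega\omega_B$ and geometric mean $g=(fe^{-u})^{1/m}$. By \eqref{tr1} and \eqref{Phi}, both $\int(\sum\lambda_i-mg)e^ud\mu$ and $\int(\sqrt g-1)^2d\mu$ are $O(\E)$. Now apply Lemma \ref{matrix}.
\end{proof}

The following is the key estimate.

\begin{proposition}\label{key}
For all $t\ge0$, we have $\E(t)\le C\big(s+\int_Xu^2d\mu\big)$.
\end{proposition}
\begin{proof}
We may assume $t\ge1$. Let $T=At$ and $U=\{L\le T\}$, where $A\ge1$ is fixed so large that $\mu(X\setminus U)\le Cs$. Choose $C_0\ge1$ with $|\rho|\le C_0L$. Then choose $C_1>0$ so that $\gamma=C_1\chi-2C_0dd^cL\ge0$.

Let $\rho_T$ be a regularized maximum of $\rho-2C_0L$ and $-4C_0T$. It equals the first function on $U$ and the second on $\{L\ge5T\}$, so it is smooth on $X$. Define
$$\theta=\omega_0+C_1\chi+dd^c\rho_T+C_2T\owp\quad\text{on }X^\circ.$$
By Lemma \ref{srf}, we can fix $C_2$ so that $\Pi:=\Gamma+C_2T\owp\ge0$ on $\{L\le5T\}$. On that set $\of+\gamma+C_2T\owp\ge0$. Thus both entries of the maximum give semipositive forms there, and $\theta\ge0$ on all of $X^\circ$.

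On $U$, the form $\theta$ restricts to $\ofy$ on the fibers, and $\theta_H\ge\Pi$. We split the trace into vertical and horizontal parts with respect to $\omega$, and apply the arithmetic-geometric means inequality to the vertical part. This gives
$$s\tr_\omega\theta\ge nf^{-1/n}+s\tr_{\omega_H}\Pi\ge nf^{-1/n}+s\lambda_{\min}\tr_{\omega_B}\Pi\quad\text{on }U.$$
Let $U'=\{L\le\delta t\}\subset U$, with $\delta\in(0,1)$ to be chosen. Lemma \ref{traces} and the bound $s^2T\le Cs$ yield
\begin{equation}\label{k1}
\int_Unf^{-1/n}e^ud\mu+s\int_{U'}e^u\lambda_{\min}\tr_{\omega_B}\Pi\,d\mu\le n+C_2sT\int W\,d\nu+Cs.
\end{equation}

We claim that the terms of order $sT$ on the two sides cancel. Since $\Gamma$ has fiberwise mean zero, Lemma \ref{wp}(a) gives
\begin{equation}\label{k2}
\int_{U'}\tr_{\omega_B}\Pi\,d\mu=C_2T\int_{\{L\le\delta t\}}W\,d\nu\ge C_2T\int W\,d\nu-\frac C\delta.
\end{equation}
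Let $b=(1-e^u\lambda_{\min})_+$. Then $0\le b\le1$, and \eqref{eig} gives $\int b^{n+1}d\mu\le\int b^2d\mu\le C\E$. The exponents $n+1$ and $p$ are conjugate. So for any $\ve>0$, Young's inequality and Lemmas \ref{srf} and \ref{wp}(a) give
\begin{equation}\label{k3}
s\int_{U'}b\,\tr_{\omega_B}\Pi\,d\mu\le\ve\E+C_\ve\big(sTe^{C\delta t}\big)^p\le\ve\E+C_\ve s.
\end{equation}
For the last inequality we fix $\delta$ small, using $p>1$.

Combining \eqref{k1}, \eqref{k2} and \eqref{k3} with $\int_Ue^ud\mu=1+O(s)$, we obtain
$$\int_Un(f^{-1/n}-1)e^ud\mu\le\ve\E+C_\ve s.$$
As $U$ is a union of fibers, $\int_U(f-1)d\mu=0$. Lemma \ref{taylor}(b) now gives
$$c\int_U(\sqrt f-1)^2d\mu\le\ve\E+C_\ve s+C\int_Xu^2d\mu.$$
The integral of $(\sqrt f-1)^2$ over $X\setminus U$ is at most $2\mu(X\setminus U)\le Cs$. Taking $\ve$ small completes the proof.
\end{proof}

\subsection{A linear equation on the base}
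Define functions on $B^\circ$ by
$$\psi=sE(\vp/s),\qquad w=\psi-(1-\kappa s)v.$$
The value $\psi(y)$ is an average of $\vp$ over $X_y$. So $w$ is uniformly bounded, and Proposition \ref{fibers} gives
\begin{equation}\label{phipsi}
|\vp-\psi|\le CsL.
\end{equation}
By \eqref{push},
\begin{equation}\label{flat}
\omega_\flat:=\int_{X_y}\omega_H\,f\,d\mu_y=(1-\kappa s)\omega_B+s\beta+dd^cw.
\end{equation}
Since $\omega_\flat>0$, Lemma \ref{parts} applies to $w$. In particular
\begin{equation}\label{trflat}
\int\tr_{\omega_B}\omega_\flat\,d\nu=m+O(s).
\end{equation}
For the flow we have $w(0)=0$, and the variation formula for $E$, applied to $e^t\psi=E(e^t\vp)$, gives
\begin{equation}\label{wdot}
\dot w+w=\int_{X_y}uf\,d\mu_y.
\end{equation}
Define
\begin{equation}\label{h}
h=\int_{X_y}(\tr_{\omega_B}\omega_H-m-u)f\,d\mu_y+s(\kappa m-\tr_{\omega_B}\beta).
\end{equation}
Taking the trace of \eqref{flat}, we find
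\begin{equation}\label{linear}
\Delta_Bw-\dot w-w=h\quad\text{if }\kappa=1,\qquad\Delta_Bw=h+u\quad\text{if }\kappa=0.
\end{equation}

\begin{lemma}\label{error}
We have $\|h\|_{L^1(\nu)}\le C\E$ and $\int|\omega_\flat-\omega_B|_{\omega_B}d\nu\le C\E^{1/4}$.
\end{lemma}
\begin{proof}
By \eqref{feq}, the arithmetic-geometric means inequality and Lemma \ref{taylor}(a),
$$(\tr_{\omega_B}\omega_H-m-u)f\ge me^{u/m}f^{1-1/m}-mf-uf\ge1-f-CQ.$$
The term $1-f$ integrates to zero on each fiber, so the negative part of $h$ has integral at most $C\E$. Also $\int h\,d\nu=-\int uf\,d\mu=O(\E)$, by Lemma \ref{parts} and \eqref{Phi}. This proves the first estimate.

Let $g=(\omega_\flat^m/\omega_B^m)^{1/m}$ and $g_0=\int_{X_y}e^{u/m}f^{1-1/m}d\mu_y$. Concavity of $\det^{1/m}$ gives $\frac1m\tr_{\omega_B}\omega_\flat\ge g\ge g_0$. By \eqref{trflat} and \eqref{Phi}, the two outer terms have integral $1+O(\E)$. Hence $\tr_{\omega_B}\omega_\flat-mg$ and $g-g_0$ are $O(\E)$ in $L^1(\nu)$. Lemma \ref{taylor}(a) gives $\|g_0-1\|_1\le C\E^{1/2}$. By Lemma \ref{matrix}, the eigenvalues $\lambda_i'$ of $\omega_\flat$ with respect to $\omega_B$ satisfy $\int\max_i(\sqrt{\lambda_i'}-1)^2d\nu\le C\E^{1/2}$. The second estimate follows by the Cauchy-Schwarz inequality.
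\end{proof}

\begin{proposition}\label{L1}
For all $t\ge0$,
$$\|w-\bar w\|_{L^1(\nu)}\le Cs,\qquad\int_t^{t+1}\E(\tau)\,d\tau\le Cs,\qquad\E(t)\le Cs^{2/3}.$$
\end{proposition}
\begin{proof}
Suppose first that $\kappa=0$. Then $u=O(s)$, so $\E\le Cs$ by Proposition \ref{key}, and $\|\Delta_Bw\|_1\le Cs$ by Lemma \ref{error}. We have
$$\xi_kw-\overline{\xi_kw}=-\int_0^\infty P_\tau\Delta_B(\xi_kw)\,d\tau.$$
Apply \eqref{semi} and let $k\to\infty$, using Lemma \ref{parts}.

Now let $\kappa=1$. Apply Duhamel's formula to $\xi_kw$ and let $k\to\infty$ in the same way. This gives
\begin{equation}\label{duh}
(w-\bar w)(t)=-\int_0^te^{-(t-\tau)}P_{t-\tau}(h-\bar h)(\tau)\,d\tau.
\end{equation}
Fix $t$ and put
$$a=1+\lambda/2,\qquad\vartheta(\tau)=e^{-a|\tau-t|},\qquad I=\int_0^\infty\vartheta\,\E\,d\tau<\infty.$$
We claim that $I\le Ce^{-t}$.

Let $\phi=\vp-\psi+w-\bar w$, a uniformly bounded function. We have $\vartheta(\tau+\tau')\le e^{a\tau'}\vartheta(\tau)$ for $\tau'\ge0$, and $a<1+\lambda$. So \eqref{duh}, \eqref{semi}, Lemma \ref{error} and \eqref{phipsi} imply
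\begin{equation}\label{a1}
\int_0^\infty\vartheta\,\|\phi\|_{L^{p_0}(\mu)}d\tau\le CI.
\end{equation}
By \eqref{wdot} and \eqref{Phi},
$$u=\phi+\dot\phi+\int_Xuf\,d\mu=\phi+\dot\phi+O(\E).$$
Multiply by $\vartheta u$, integrate over $X\times[0,\infty)$, and integrate the term containing $\dot\phi$ by parts in time. Since $|\vartheta'|\le a\vartheta$, we get
\begin{equation}\label{a2}
\int_0^\infty\vartheta\,\|u\|^2_{L^2(\mu)}d\tau\le Ce^{-at}+C\int_0^\infty\vartheta\,\epsilon(\tau)\big(\|\phi\|_{L^{p_0}(\mu)}+\E\big)d\tau.
\end{equation}
Here $\epsilon(\tau)$ is the sum of the norms of $u$ and $\dot u$ in $L^{p_0/(p_0-1)}(\mu)$. By Lemma \ref{known}(a), it is bounded and tends to $0$.

For any $t_0$, the part of the last integral over $[0,t_0]$ is at most $C(t_0)e^{-at}$. Also $\int_0^\infty\vartheta e^{-\tau}d\tau\le Ce^{-t}$, as $a>1$. Proposition \ref{key}, \eqref{a1} and \eqref{a2} therefore give
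$$I\le C(t_0)e^{-t}+C\Big(\sup_{\tau\ge t_0}\epsilon(\tau)\Big)I,$$
where the last constant is independent of $t_0$ and $t$. Taking $t_0$ large proves the claim.

The second estimate of the proposition is now immediate. The first follows from \eqref{duh} and \eqref{semi}, which give $\|(w-\bar w)(t)\|_1\le CI$. Finally, $\|u\|_{L^2(\mu)}$ is bounded and uniformly Lipschitz in time, so
$$\|u(t)\|_{L^2(\mu)}^3\le C\int_t^{t+1}\|u\|^2_{L^2(\mu)}d\tau\le Cs.$$
Proposition \ref{key} then gives the third estimate.
\end{proof}

\section{Collapsing estimates away from the singular set}\label{secloc}

In this section we prove parts (i) and (ii) of the main theorems. All estimates are on compact subsets of $X^\circ$, and we may assume that $t$ is large.

Write $g=O_\infty(s^a)$ if $\|g\|_{C^k(K,\omega_0)}\le C_{K,k}s^a$ for all compact $K\subset X^\circ$ and all $k$. We use the interpolation inequalities in the following form. If $g=O_\infty(s^{-A})$ for some fixed $A$, and $g=O(s^a)$ in $L^1_{\rm loc}(X^\circ)$, then $g=O_\infty(s^{a-\ve})$ for every $\ve>0$. Below, a statement involving $\ve$ is asserted for every $\ve>0$.

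Define $\zeta=(\vp-\psi)/s-\rho$, so that
\begin{equation}\label{decomp}
\omega=(1-\kappa s)\omega_B+dd^cw+s(\of+dd^c\zeta).
\end{equation}

\begin{lemma}\label{almost}
Each of $dd^cw$, $\zeta$ and $f-1$ is $O_\infty(s^{1-\ve})$.
\end{lemma}
\begin{proof}
By Lemma \ref{known}(a),(c) and elliptic regularity, $\vp=O_\infty(1)$. By Proposition \ref{L1} and \eqref{phipsi}, $\vp-v-\bar w$ is $O(s)$ in $L^1$. Interpolation gives
\begin{equation}\label{al}
\omega-\omega_B=O_\infty(s^{1-\ve}).
\end{equation}
In local product coordinates, the mixed components of $\omega$ are thus $O(s^{1-\ve})$, while the inverse of its fiber block is $O(s^{-1})$. Hence $\omega_H=\omega_B+O(s^{1-\ve})$ in $C^0$. By \eqref{feq} and Lemma \ref{known}(c), $\log f$ has oscillation $O(s^{1-\ve})$ on each fiber. As $f$ has fiberwise mean $1$, we get $f-1=O(s^{1-\ve})$ in $C^0$.

On $X_y$, the metric $\theta=\ofy+dd^c\zeta$ is uniformly equivalent to $\ofy$. Since $E(\rho+\zeta)=E(\rho)=0$, the function $\zeta$ has mean zero for the measure $\sum_j\theta^j\wedge\ofy^{n-j}$. The Poincar\'e inequality gives
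\begin{align*}
c\int_{X_y}\zeta^2d\mu_y&\le\sum_{j=0}^{n-1}\int_{X_y}i\partial\zeta\wedge\db\zeta\wedge\theta^j\wedge\ofy^{n-1-j}\\
&=V\int_{X_y}\zeta(1-f)\,d\mu_y.
\end{align*}
So $\zeta=O(s^{1-\ve})$ in $L^2_{\rm loc}$. The formula for $E$ shows that $\zeta=O_\infty(s^{-n-1})$, and interpolation gives $\zeta=O_\infty(s^{1-\ve})$. The claim for $f=\theta^n/\ofy^n$ follows. The claim for $dd^cw$ follows from \eqref{decomp} and \eqref{al}.
\end{proof}

\begin{proof}[Proof of part {\rm(i)} of Theorems \ref{main1} and \ref{main2}]
By \eqref{decomp} and Lemma \ref{almost},
\begin{equation}\label{omH}
\omega_H=\omega_B+dd^cw+O_\infty(s)=\omega_B+O_\infty(s^{1-\ve}).
\end{equation}
Using \eqref{feq}, we rewrite \eqref{h} as
\begin{align*}
h={}&\int_{X_y}\Big(\tr_{\omega_B}\omega_H-m-\log\frac{\omega_H^m}{\omega_B^m}\Big)f\,d\mu_y\\
&-\int_{X_y}(f\log f-f+1)\,d\mu_y+O_\infty(s).
\end{align*}
The two integrands vanish to second order at $\omega_H=\omega_B$ and at $f=1$ respectively. They are therefore $O_\infty(s^{2-\ve})$, and $h=O_\infty(s)$.

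If $\kappa=0$, then \eqref{linear}, Proposition \ref{L1} and interior elliptic estimates give $w-\bar w=O_\infty(s)$.

If $\kappa=1$, fix $t$ and consider $\tilde w(\tau)=w(\tau)-e^{t-\tau}\bar w(t)$ for $\tau\in[t-1,t]$. It solves the same equation \eqref{linear} as $w$. By \eqref{wdot} and \eqref{Phi}, $\frac{d}{d\tau}\bar w+\bar w=O(\E)$. So Proposition \ref{L1} gives $\|\tilde w(\tau)\|_{L^1(\nu)}\le Ce^{-t}$ on this interval. Interior estimates for the fixed parabolic operator $\partial_\tau-\Delta_B+1$ again give $w-\bar w=O_\infty(s)$.

In both cases $dd^cw=O_\infty(s)$. By \eqref{decomp}, $\omega-\omega_B=O_\infty(s)$.
\end{proof}

\begin{proof}[Proof of part {\rm(ii)}]
We must show that $dd^c\zeta|_{X_y}$ is $O(s)$ in every $C^k$ norm. By \eqref{omH} we now have $\omega_H=\omega_B+O_\infty(s)$. So \eqref{feq} and Lemma \ref{almost} give
$$u=\log f+O_\infty(s)=\Delta_y\zeta+O_\infty(s).$$
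If $\kappa=0$, this says that $\Delta_y\zeta=O_\infty(s)$.

If $\kappa=1$, then $\vp=w+(1-s)v+s(\rho+\zeta)$ gives $u=w+\dot w+s\dot\zeta$. So for $k\ge1$, the function $\zeta_k=\Delta_y^k\zeta$ has mean zero on $X_y$ and satisfies $\dot\zeta_k=e^t\Delta_y\zeta_k+O(1)$. Hence
$$\frac d{dt}\|\zeta_k\|_{L^2(\mu_y)}\le-ce^t\|\zeta_k\|_{L^2(\mu_y)}+C,$$
which implies $\|\zeta_k\|_{L^2(\mu_y)}\le Ce^{-t}$. In both cases, elliptic estimates on the fibers complete the proof.
\end{proof}

\section{The rate of Gromov-Hausdorff convergence}\label{secgh}

In this section we prove part (iii). Write $d_t$ for the distance of $\omega(t)$.

Let $\mathfrak v(r)$ be the measure of a ball of radius $r\le1$ about a given point, in either $(X,d_t,\mu)$ or $(B^\circ,d_B,\nu)$. Applying Lemma \ref{known}(d) or \eqref{sobB} to $(r-\mathrm{dist})_+$ gives $r^2\mathfrak v(r/2)^{1/q}\le C\mathfrak v(r)$. The usual iteration yields
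\begin{equation}\label{balls}
\mathfrak v(r)\ge cr^{2q'}.
\end{equation}
In particular these spaces have uniformly bounded diameter, and each is covered by at most $Cr^{-2q'}$ balls of radius $r$.

\begin{lemma}\label{smooth}
Let $0<\tau\le1\le t$. Suppose that $g\in W^{1,2}(X)$ satisfies $|g|\le A$ and
$$\int_X\big(|\nabla g|^2_{\omega(t')}-1\big)_+d\mu\le A\tau^{q'+1}\quad\text{for all }t'\in[t-\tau,t].$$
Then there is a $1$-Lipschitz function $\tilde g$ on $(X,d_t)$ with $|\tilde g|\le A$ and $\|\tilde g-g\|_{L^1(\mu)}\le C(A)\sqrt\tau$.
\end{lemma}
\begin{proof}
By approximation we may assume that $g$ is smooth. Let $g_{t'}$ solve the heat equation on $[t-\tau,t]$ with initial value $g$. We use the evolving metric if $\kappa=1$, and the fixed metric $\omega(t)$ if $\kappa=0$. Then $|g_{t'}|\le A$, and the Bochner formula gives
$$(\partial_{t'}-\Delta)|\nabla g_{t'}|^2\le|\nabla g_{t'}|^2.$$
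So $(e^{-(t'-t+\tau)}|\nabla g_{t'}|^2-1)_+$ is a nonnegative subsolution.

The Sobolev constants are uniform, and the logarithm of the volume form has bounded time derivative. By Moser iteration, the supremum of this subsolution at time $t$ is at most $C\tau^{-q'}$ times its initial $L^1(\mu)$ norm. Hence $|\nabla g_t|\le1+C\tau$.

Next, integration by parts and Young's inequality give
$$\frac d{dt'}\int_X(g_{t'}-g)^2e^ud\mu\le C\int_X|\nabla g|^2d\mu+C\le C.$$
So $\|g_t-g\|_{L^2(\mu)}\le C\sqrt\tau$, and we can take $\tilde g=g_t/(1+C\tau)$.
\end{proof}

From now on let $t\ge1$, and define $\tau$ by $\tau^{q'+1}=s^{1/6}$.

\begin{lemma}\label{lip}
Every $1$-Lipschitz function on $(B^\circ,d_B)$ lies within $C\sqrt\tau$ in $L^1(\mu)$ of a $1$-Lipschitz function on $(X,d_t)$. The same holds with the two spaces interchanged.
\end{lemma}
\begin{proof}
Subtracting a constant, we may assume that the given function $g$ is uniformly bounded.

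Let $g$ be $1$-Lipschitz on $B^\circ$. Its pullback satisfies $|\nabla g|^2_\omega\le\lambda_{\max}$, with $\lambda_i$ as in \eqref{eig}. It lies in $W^{1,2}(X)$, since $S$ has real codimension at least two. On the time interval $[t-1,t]$, \eqref{eig} and Proposition \ref{L1} give
$$\int_X(|\nabla g|^2_\omega-1)_+d\mu\le C\E^{1/2}\le Cs^{1/3}.$$
So Lemma \ref{smooth} applies.

Conversely, let $g$ be $1$-Lipschitz on $(X,d_t)$. By approximation we may assume that $g$ is smooth. Put $g_\flat(y)=\int_{X_y}gf\,d\mu_y$. We have
$$\int_{X_y}\big|\nabla(g|_{X_y})\big|^2_{\ofy}d\mu_y\le C\int_{X_y}\tr_{\ofy}(\omega|_{X_y})\,d\mu_y\le Cs.$$
By Proposition \ref{fibers}, the first eigenvalue of $\ofy$ is at least $c/L$. Hence
\begin{equation}\label{gflat}
\|g-g_\flat\|_{L^1(\mu)}\le C\int\sqrt{sL}\,d\nu+C\|f-1\|_{L^1(\mu)}\le Cs^{1/3}.
\end{equation}

Let $Y$ be a real vector field on $B^\circ$, with $\omega$-horizontal lift $\tilde Y$. Since $\omega$ is closed, the flow of $\tilde Y$ preserves the restrictions of $\omega$ to the fibers, and so it preserves the measures $f\mu_y$. Therefore
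$$|Yg_\flat|^2=\Big|\int_{X_y}(\tilde Yg)f\,d\mu_y\Big|^2\le\int_{X_y}|\tilde Y|^2_\omega\,f\,d\mu_y=|Y|^2_{\omega_\flat}.$$
Lemma \ref{error} and Proposition \ref{L1} now give
$$\int(|\nabla g_\flat|^2_{\omega_B}-1)_+d\nu\le Cs^{1/6}.$$
By Lemma \ref{wp}(b), we can fix $k$ so large that this bound and \eqref{gflat} also hold for $\xi_kg_\flat$, after doubling the constants.

As $t'\to\infty$, the horizontal part of $\omega(t')$ converges to $\omega_B$ uniformly over the support of $\xi_k$. So Lemma \ref{smooth} applies to $\xi_kg_\flat$ at all large times $t'$, with the same $\tau$. It produces uniformly bounded functions $\tilde g_{t'}$, which are $1$-Lipschitz for $d_{t'}$ and within $C\sqrt\tau$ of $g$ in $L^1(\mu)$.

Since $\omega(t')\to\omega_B$ locally uniformly on $X^\circ$, a subsequence of the $\tilde g_{t'}$ converges locally uniformly on $X^\circ$. Along any path in $X^\circ$, the limit changes by at most the $\omega_B$-length of the path. It is therefore the pullback of a $1$-Lipschitz function on $(B^\circ,d_B)$, and it lies within $C\sqrt\tau$ of $g$ in $L^1(\mu)$.
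\end{proof}

\begin{proof}[Proof of part {\rm(iii)} of Theorems \ref{main1} and \ref{main2}]
Let $0<r\le1$. For $x\in X$ and $y\in B^\circ$, put
$$A_{x,y}=\{z\in X^\circ:\ d_t(x,z)<r,\ d_B(y,\pi(z))<r\}.$$
Write $x\sim y$ if $\mu(A_{x,y})\ge c_0r^{4q'}$. By \eqref{balls} and the covering bound, we can fix $c_0>0$ so that every $x$ is related to some $y$, and every $y$ to some $x$.

Suppose that $x\sim y$ and $x'\sim y'$. Apply Lemma \ref{lip} to $d_B(y,\cdot)$, and compare the averages over $A_{x,y}$ and $A_{x',y'}$. This gives
$$d_B(y,y')\le d_t(x,x')+4r+C\sqrt\tau\,r^{-4q'}.$$
Applying Lemma \ref{lip} to $d_t(x,\cdot)$ gives the same inequality with the two distances interchanged. Since $B^\circ$ is dense in $\hat B$, we conclude that
$$d_{\rm GH}\big((X,d_t),(\hat B,d_B)\big)\le C\big(r+\sqrt\tau\,r^{-4q'}\big).$$
Choosing $r^{4q'+1}=\sqrt\tau$ proves (iii), with $\eta^{-1}=12(q'+1)(4q'+1)$. This number depends only on $N$.
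\end{proof}

\begin{thebibliography}{99}
\bibitem{BCS} Braun, M., Choi, Y.-J., Schumacher, G. \emph{K\"ahler forms for families of Calabi-Yau manifolds}, Publ. Res. Inst. Math. Sci. {\bf 56} (2020); see also arXiv:1508.00323.
\bibitem{Cao} Cao, Junyu. \emph{Asymptotics of small eigenvalues on degenerations of K\"ahler manifolds}, arXiv:2605.08023.
\bibitem{CGP} Cao, Junyan, Guenancia, H., P\u aun, M. \emph{Variation of singular K\"ahler-Einstein metrics: Kodaira dimension zero}, with an appendix by V. Tosatti, J. Eur. Math. Soc. {\bf 25} (2023).
\bibitem{Da} Davies, E.B. \emph{Heat kernels and spectral theory}, Cambridge University Press, 1989.
\bibitem{De} Demailly, J.-P. \emph{Complex analytic and differential geometry}, online book.
\bibitem{DP} Demailly, J.-P., P\u aun, M. \emph{Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold}, Ann. of Math. {\bf 159} (2004), 1247--1274.
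\bibitem{DGG} Di Nezza, E., Guedj, V., Guenancia, H. \emph{Families of singular K\"ahler-Einstein metrics}, J. Eur. Math. Soc. {\bf 25} (2023).
\bibitem{FL} Fang, H., Lu, Z. \emph{Generalized Hodge metrics and BCOV torsion on Calabi-Yau moduli}, arXiv:math/0310007.
\bibitem{FZ} Fong, F.T.-H., Zhang, Z. \emph{The collapsing rate of the K\"ahler-Ricci flow with regular infinite time singularity}, J. reine angew. Math. {\bf 703} (2015), 95--113.
\bibitem{GS} Griffiths, P., Schmid, W. \emph{Locally homogeneous complex manifolds}, Acta Math. {\bf 123} (1969), 253--302.
\bibitem{Gr} Gromov, M. \emph{Metric structures for Riemannian and non-Riemannian spaces}, Birkh\"auser, 1999, Chapter $3\frac12$.
\bibitem{GW} Gross, M., Wilson, P.M.H. \emph{Large complex structure limits of $K3$ surfaces}, J. Differential Geom. {\bf 55} (2000), 475--546.
\bibitem{GPSS} Guo, B., Phong, D.H., Song, J., Sturm, J. \emph{Sobolev inequalities on K\"ahler spaces}, arXiv:2311.00221.
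\bibitem{HLT} Hein, H.-J., Lee, M.-C., Tosatti, V. \emph{Collapsing immortal K\"ahler-Ricci flows}, arXiv:2405.04208.
\bibitem{HT} Hein, H.-J., Tosatti, V. \emph{Smooth asymptotics for collapsing Calabi-Yau metrics}, Comm. Pure Appl. Math. {\bf 78} (2025).
\bibitem{J} Jian, W. \emph{Convergence of scalar curvature of K\"ahler-Ricci flow on manifolds of positive Kodaira dimension}, arXiv:1805.07884.
\bibitem{Kong} Kong, W. \emph{Higher-order Ricci estimates along immortal K\"ahler-Ricci flows}, arXiv:2603.24380.
\bibitem{LTZ} Lee, M.-C., Tosatti, V., Zhang, J. \emph{Gromov-Hausdorff limits of immortal K\"ahler-Ricci flows}, arXiv:2602.19913.
\bibitem{LY} Li, P., Yau, S.-T. \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. {\bf 156} (1986), 153--201.
\bibitem{Li2} Li, Y. \emph{A gluing construction of collapsing Calabi-Yau metrics on $K3$ fibred $3$-folds}, Geom. Funct. Anal. {\bf 29} (2019).
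\bibitem{Li} Li, Y. \emph{Uniform Skoda integrability and Calabi-Yau degeneration}, arXiv:2006.16961.
\bibitem{LT} Li, Y., Tosatti, V. \emph{Diameter bounds for degenerating Calabi-Yau metrics}, arXiv:2006.13068.
\bibitem{Sch} Schumacher, G. \emph{Positivity of relative canonical bundles and applications}, Invent. Math. {\bf 190} (2012), 1--56.
\bibitem{ST} Song, J., Tian, G. \emph{Canonical measures and K\"ahler-Ricci flow}, J. Amer. Math. Soc. {\bf 25} (2012), 303--353.
\bibitem{ST3} Song, J., Tian, G. \emph{Bounding scalar curvature for global solutions of the K\"ahler-Ricci flow}, Amer. J. Math. {\bf 138} (2016), 683--695.
\bibitem{STZ} Song, J., Tian, G., Zhang, Z. \emph{Collapsing behavior of Ricci-flat K\"ahler metrics and long time solutions of the K\"ahler-Ricci flow}, arXiv:1904.08345.
\bibitem{Sz} Sz\'ekelyhidi, G. \emph{Gromov-Hausdorff limits of collapsing Calabi-Yau fibrations}, preprint, 2025.
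\bibitem{To} Tosatti, V. \emph{Adiabatic limits of Ricci-flat K\"ahler metrics}, J. Differential Geom. {\bf 84} (2010), 427--453.
\bibitem{TWY} Tosatti, V., Weinkove, B., Yang, X. \emph{The K\"ahler-Ricci flow, Ricci-flat metrics and collapsing limits}, Amer. J. Math. {\bf 140} (2018); arXiv:1408.0161.
\bibitem{ZZ} Zhang, L., Zhang, Z. \emph{Finite time noncollapsing K\"ahler-Ricci flow: Gaussian type heat kernel, Gromov-Hausdorff limits}, arXiv:2610.21824.
\end{thebibliography}
\end{document}
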